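\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\gr}{gr}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{A Polynomial Bound for Free Actions on Products of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finite group which acts freely on a finite dimensional
complex homotopy equivalent to a product of $k$ spheres has rank at most
$k^3$. Nothing is assumed about the primes involved, the dimensions of the
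spheres or the action on homology; earlier bounds of this generality were
exponential in $k$. We also establish the sharp bound $r\le k$ for free,
homologically trivial actions of $(\bbZ/p)^r$ on a product of any number
$k$ of odd spheres having $d$ distinct dimensions, provided $p>2^{d+1}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group, and let $r(G)$ be the largest $r$ such that $G$
contains $(\bbZ/p)^r$ for some prime $p$. By the work of P.~A.~Smith
\cite{S} and Swan \cite{Sw}, $G$ acts freely on a finite complex homotopy
equivalent to a sphere exactly when $r(G)\le1$. Adem and Smith \cite{AS}
showed that a $p$--group acts freely on a finite complex
$X\simeq\bbS^n\times\bbS^m$ exactly when its rank is at most two; here the
necessity is a theorem of Heller \cite{He}. Any extension of these
characterizations to more spheres runs into the {\sl rank conjecture}: if
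$G$ acts freely on a product of $k$ spheres, then $r(G)\le k$.

For spheres of equal dimension the basic results are due to Carlsson
\cite{C}, Browder \cite{Br} and Adem--Browder \cite{AB}. Okutan and
Yal\c{c}\i n \cite{OY} treat dimensions which are large compared with their
differences, and Hanke \cite{Ha} treats primes $p>3\dim X$. VandeBogert
\cite{V} has recently settled the case $p=2$, and has announced with Walker
an inequality which gives $r\le k(p-1)/\log_2p$ at every prime. If one asks
for a bound in terms of $k$ alone, however, then to our knowledge nothing
better is available than the exponential estimate $2^k-1$ coming from
\cite{Br}.

In this paper we replace the exponential by a polynomial. Throughout, all
spheres have positive dimension and all actions are cellular.

\begin{theorem}\label{main}
If a finite group $G$ acts freely on a finite dimensional complex
$X\simeq\bbS^{n_1}\times\dots\times\bbS^{n_k}$, then $r(G)\le k^3$.
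\end{theorem}

The same method gives the conjectured bound in a range where, in contrast
with \cite{Ha}, the prime does not have to grow with the number of spheres.

\begin{theorem}\label{sharp}
Let $X$ be a finite dimensional complex whose mod $p$ cohomology is an
exterior algebra on $k$ classes of odd degrees $n_1\le\dots\le n_k$, and
let $d$ be the number of distinct degrees. Assume one of the following:
\begin{enumerate}
\item $p>2^{d+1}$;
\item $n_1\ge3$ and $p>n_k$;
\item $n_k\le 2n_1$ and $p\ge2d+2$.
\end{enumerate}
If $(\bbZ/p)^r$ acts on $X$, trivially on $H^*(X,\bbF_p)$, then some
isotropy subgroup has rank at least $r-k$. In particular $r\le k$ if the
action is free, and $r\le k+1$ if its isotropy subgroups have periodic
cohomology.
\end{theorem}

For example, the rank conjecture holds for homologically trivial actions on
$(\bbS^a)^k\times(\bbS^b)^l$ at every prime $p\ge11$, for all odd $a,b$ and
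all $k,l$. We do not prove the conjecture in general.

Our starting point is the argument of Allday and Halperin \cite{AH} for
torus actions, which Hanke adapted to $p$--tori using tame homotopy theory.
In a Sullivan model for the Borel construction, each odd generator of the
fiber contributes one polynomial equation, and the variety of the
equivariant cohomology contains the common zeros of these equations. Mod $p$
cochains have no such commutative model, and the tame approximation is
limited by the dimension of $X$. We use instead a filtration on the
$E_\infty$--algebra of cochains which plays the role of word length. It is
arranged so that the Steenrod operations, and all the higher structure
attached to them, respect the filtration for reasons of degree. Only a short
list of obstructions remains, and these are our equations. Working cell by
cell with graded and filtered $E_\infty$--algebras is a technique we borrow
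from \cite{GKR}.

\section{Weighted Algebras}

Until Section~6, $p$ is an odd prime and $\bbF=\bbF_p$. All complexes are
cochain complexes over $\bbF$, and diagrams, fibers and quotients are
understood in the derived sense. An {\sl algebra} is an
$E_\infty$--algebra; see \cite{GKR}, \cite{Lu} for background. An ordinary
graded--commutative $\bbF$--algebra is regarded as an algebra with zero
differential. To attach a cell of degree $e$ along a map $\bbF[-e-1]\to A$
is to kill this map by a pushout of algebras. Forgetting a filtration and
passing to the associated graded are symmetric monoidal functors which
preserve colimits, so both commute with attaching cells.

\begin{definition}
A \emph{weighted complex} is a complex $N$ with an exhaustive increasing
filtration $W_vN$, which is zero for $v<0$ and jumps only at the elements of
a fixed finitely generated submonoid of $[0,\infty)$. An element of $W_vN$
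of degree $n$ is said to have \emph{defect} at least $pn-v$. We call $N$
\emph{positive} if $H^n(\gr_vN)=0$ whenever $v>pn$.
\end{definition}

Defects add under products, and the differential raises them by at least
$p$. Here $\gr_v$ always refers to the weights. If $N$ is positive, then
\begin{equation}\label{vanish}
H^n(N/W_vN)=0\qquad\text{for } v\ge pn .
\end{equation}

Let $H$ be a finite tensor product of algebras of the form $\bbF[z]/(z^2)$,
or $\bbF[z]$ with $|z|$ even, where $|z|>0$. Give each generator a defect
$\delta(z)$, hence a weight $w(z)=p|z|-\delta(z)$, subject to
\begin{equation}\label{adm}
0\le\delta(z)\le p-2\ \text{ if } z^2=0,\qquad
0\le\delta(z)\le 2p-3\ \text{ otherwise.}
\end{equation}
We grade each factor of $H$ by {\sl order}, with $z$ in order one. A class
or cell of order $a$ has {\sl internal degree} $a|z|$ and weight $aw(z)$.

\begin{lemma}\label{cells}
Each factor of $H$ is obtained from $\bbF$, as a graded algebra, by
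attaching the following cells in increasing order:
\begin{enumerate}
\item the generator $z$;
\item if $|z|$ is even and $z^2=0$, a cell $y$ of order two and degree
$2|z|-1$;
\item cells of order at least $p$, each of which has a degree $e$ and a
weight $w$ satisfying $w\ge p(e+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Attach cells one order at a time, along a basis for the cohomology of the
fiber of the map to the given algebra. The attaching maps are decomposable,
so the cells form a basis for the cohomology of the derived indecomposables.
In orders less than $p$ the symmetric groups involved have order prime to
$p$, so free algebras agree there with free graded--commutative algebras.
Hence (1) and (2) are the only cells in these orders.

Put $n=|z|$ and $\delta=\delta(z)$, and consider a cell of order $a\ge p$
and degree $e$. Suppose first that $z^2=0$. The derived indecomposables of
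the square zero algebra are given in order $a$ by
\[
\bigl(P(a)\otimes\bbF[-n]^{\otimes a}\bigr)_{h\Sigma_a},
\]
where $P$ is the bar construction on the commutative operad. The homology of
$P(a)$ is concentrated in homological degree $a-1$ (see \cite{Ch},
\cite{F}). Homotopy orbits can only lower the top cohomological degree, so
$e\le an-a+1$. Thus
\[
p(e+1)-w\le a\delta-p(a-2)\le 2p-2a\le0 .
\]
In the polynomial case, the suspension $\bbF\otimes_{\bbF[z]}\bbF$ is
concentrated in orders zero and one, so it is the square zero algebra on a
class of degree $n-1$. Suspension lowers the degrees of the indecomposables
by one. The previous estimate therefore gives $e\le a(n-1)-a+2$, and
\[
p(e+1)-w\le a\delta-p(2a-3)\le 3p-3a\le 0. \qedhere
\]
\end{proof}

Tensoring these cell structures, we obtain one for $H$. Let $H^{(D)}$ be
the algebra formed by the cells of internal degree at most $D$. The map
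$H^{(D)}\to H$ is an equivalence in internal degrees at most $D$.

\begin{definition}
Let $B$ be a positive weighted algebra. A \emph{deformation} of $H$ over $B$
is an algebra $A$ over the underlying algebra of $B$, with an exhaustive
multiplicative filtration $B=F_0A\to F_1A\to\cdots$ whose associated graded
$B$--algebra is identified with $B\otimes H$, graded by internal degree. A
\emph{weighting} of $A$ is a lift of all these data to weighted
$B$--algebras, where $B\otimes H$ carries the tensor product weights.
\end{definition}

The same definition applies with $H^{(D)}$ in place of $H$. The next result
is the basis for everything that follows.

\begin{proposition}\label{lift}
A deformation $A$ of $H$ is the colimit of deformations $A^{(D)}$ of
$H^{(D)}$, with $F_jA^{(D)}\simeq F_jA$ for $j\le D$. Suppose that
$A^{(D-1)}$ has been weighted. Then to each cell of type (1) or (2) in
internal degree $D$, of degree $e$ and weight $w$, there is associated an
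obstruction in
\[
H^{e+1}(F_{D-1}A/W_wF_{D-1}A).
\]
If these obstructions vanish, the weighting extends to $A^{(D)}$. The
construction commutes with base change along maps of positive weighted
algebras $B\to B'$.

For a generator $z$, the obstruction is the class of the coboundary
$\varphi\in F_{D-1}A$ of any cochain in $F_DA$ lifting $1\otimes z$. If
$\varphi$ is a cocycle of $W_wF_{D-1}A$, it may be used as the weighted
attaching map of $z$.
\end{proposition}

\begin{proof}
Put $A^{(0)}=B$. Suppose that $A^{(D-1)}\to A$ has been constructed, with
associated graded $B\otimes H^{(D-1)}\to B\otimes H$. This map is an
equivalence on $F_{D-1}$, so its fiber on $F_D$ agrees with its fiber on
$F_D/F_{D-1}$. The latter is the free $B$--module on the attaching maps of
the cells of $H$ in internal degree $D$. Thus each such cell determines a map
\[
\alpha\colon\bbF[-e-1]\to F_DA^{(D-1)}
\]
together with a null homotopy in $F_DA$, and these lift the corresponding
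data for $H$. Attaching cells in filtration $D$ along the maps $\alpha$
defines $A^{(D)}\to A$.

Now suppose that $A^{(D-1)}$ is weighted, and write $F_j=F_jA^{(D-1)}$. The
projection of $\alpha$ to $F_D/F_{D-1}$ is the attaching map in
$H^{(D-1)}$, which comes with a lift to $W_w(F_D/F_{D-1})$. Hence $\alpha$
defines a map into the pullback
\[
F_D\times_{F_D/F_{D-1}}W_w(F_D/F_{D-1}).
\]
The natural map from $W_wF_D$ to this pullback has cofiber
$F_{D-1}/W_wF_{D-1}$. We obtain an obstruction in the group indicated,
which vanishes exactly when $\alpha$ has a compatible lift to $W_wF_D$. If
all these lifts exist, we attach the cells along them in filtration $D$ and
weight $w$, and the result is a weighting of $A^{(D)}$.

The complex $F_{D-1}$ is positive, since it is an iterated extension of the
complexes $B\otimes H_j$ with $j<D$. By Lemma~\ref{cells} and
(\ref{vanish}), the obstruction group is zero for every cell of type (3).
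For a generator the attaching map in $H^{(D-1)}$ is zero, which gives the
stated description. Each step is preserved by base change.
\end{proof}

\section{Equations from the Borel Construction}

Let $E=(\bbZ/p)^r$, so that
$H^*(BE)=\bbF[t_1,\dots,t_r]\otimes\Lambda(\e_1,\dots,\e_r)$ with
$|t_a|=2$ and $|\e_a|=1$; coefficients are in $\bbF$ unless indicated. In
Sections 3--5 we fix a fibration $X\to M\to BE$ such that $E$ acts trivially
on $H^*(X)$ and
\[
H^*(X)=\bigotimes_{i=1}^k\bbF[x_i]/(x_i^2),\qquad |x_i|=n_i,\qquad
1\le n_1\le\dots\le n_k .
\]
We write $\rho(M)$ for the Krull dimension of the image of
$\bbF[t_1,\dots,t_r]$ in $H^*(M)$. Our goal is to bound $\rho(M)$ from
below. The equations will lie in a second, strictly commutative copy of the
polynomial ring.

\begin{definition}
A \emph{coefficient ring} is a quotient $K$ of $\bbF[\tau_1,\dots,\tau_r]$,
$|\tau_a|=2$, by a proper homogeneous ideal, together with a multiplicative
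weight filtration by graded subspaces such that $W_{pn}K^n=K^n$. It is
\emph{plain} if $W_vK^n=0$ for $v<pn$.
\end{definition}

Thus the elements of $K$ have defect at least zero, and exactly zero in the
plain case.

\begin{lemma}\label{base}
The algebra $C^*(BE)\otimes K$ underlies a positive weighted $K$--algebra
$B$, which is built from free $K$--modules on the monomials in classes
$\e_a$ of defect $p-2$ and classes $s_a$ of defect $2p-3$. The class
$s_a\in H^2(W_3B)$ maps to $t_a-\tau_a$. Moreover $A=C^*(M)\otimes K$ is a
deformation of $H^*(X)$ over $B$.
\end{lemma}

\begin{proof}
Filter the cochain algebra of a space by the truncations
$F_D=\tau^{\le D}$. This filtration is functorial and multiplicative. Its
$D$--th graded piece is concentrated in degree $D$, so the associated graded
algebra is the ordinary cohomology ring.

It follows that $C^*(BE)\otimes K$ is a deformation of $H^*(BE)$ over $K$.
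Give the exterior generators defect $p-2$ and the polynomial generators
defect $2p-3$, as allowed by (\ref{adm}). There are no cells of type (2).
The generators lift to the cohomology classes $\e_a$ of $F_1$ and
$t_a-\tau_a$ of $F_2$, so in Proposition~\ref{lift} we can use these lifts
with $\varphi=0$. This produces $B$. We make this construction once, for the
plain polynomial ring, and obtain all other cases by base change.

Next apply the truncations to the local system of algebras $C^*(X)$ over
$BE$. The associated graded is the constant local system $H^*(X)$. Taking
derived sections and tensoring with $K$ gives the required filtration of
$A$.
\end{proof}

Choose defects $\delta_i=\delta(x_i)$ in $[0,p-2]$, and suppose that
$A^{(D-1)}$ has been weighted. Then $F_{D-1}A$ is a weighted cell module
over $K$. We can therefore represent it by a strict differential graded
$K$--module, which is free on the monomials
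\[
\mu=s^{\nu}\e_Jx_I,\qquad |x_I|<D,
\]
and contains $B$ as the span of those with $I=\emptyset$. In this model the
defect of $c\mu$ is the sum of the defects of $c\in K$ and of the factors of
$\mu$.

An obstruction from Proposition~\ref{lift} is represented by a cochain
$\sum c_\mu\mu$. It vanishes as soon as every term has defect at least the
{\sl threshold} $\theta=p(e+1)-w$. We have
\begin{equation}\label{threshold}
\theta=\delta_i+p\ \text{ for the cell } x_i,\qquad
\theta=2\delta_i\ \text{ for the cell } y_i .
\end{equation}
Call $\mu$ {\sl bad} if its defect is less than $\theta$ and its degree has
the same parity as $e+1$. As $K$ is evenly graded, the obstruction vanishes
after we divide $K$ by the coefficients of the bad monomials. Note that the
coefficient of a monomial $x_I$ has positive degree, because
$|x_I|<D\le e+1$.

\begin{lemma}\label{dimension}
If $A$ has a weighting over a plain coefficient ring $K$, then
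$\rho(M)\ge\dim K$.
\end{lemma}

\begin{proof}
Let $g$ be a homogeneous polynomial such that $g(t)\in H^n(BE)$ maps to zero
in $H^*(M)$. The class $g(\tau+s)\in H^n(W_{pn}A)$ maps to
$g(t)\otimes1=0$ in $H^n(A)$. By (\ref{vanish}) we have
$H^{n-1}(A/W_{pn}A)=0$, so $g(\tau+s)$ is itself zero. Each $s_a$ has
positive defect, so the image of this class in $H^n(\gr_{pn}A)$ is
represented by $g(\tau)\cdot1$. Our model of $\gr_{pn}A$ is zero in degree
$n-1$, since an element there would have negative defect. Hence $g(\tau)=0$
in $K$. We conclude that $K$ is a quotient of the image of $\bbF[t]$ in
$H^*(M)$.
\end{proof}

\section{Products of Odd Spheres}

When all the $n_i$ are odd, we can try to choose the defects so that each
sphere contributes a single equation.

\begin{theorem}\label{odd}
Assume that every $n_i$ is odd. Suppose that there is a function $\omega$
from the set $\{n_1,\dots,n_k\}$ to the interval $[4,p]$ such that, for
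$m,m',n$ in this set,
\[
\omega(n)\ge\omega(m)+2\ \text{ if } m<n,\qquad
\omega(n)\ge\omega(m)+\omega(m')\ \text{ if } m+m'<n .
\]
Then $\rho(M)\ge r-k$.
\end{theorem}

\begin{proof}
Put $\delta_i=p-\omega(n_i)$. There are no cells $y_i$, and the threshold
for $x_i$ is $\theta=2p-\omega(n_i)\le2p-4$. A monomial $\mu\ne1$ of even
degree with $|x_I|<n_i$ is divisible by a monomial of one of the forms
\[
s_a,\qquad \e_a\e_b,\qquad \e_ax_j,\qquad x_jx_l .
\]
These have defects $2p-3$, $2p-4$, $2p-2-\omega(n_j)$ and
$2p-\omega(n_j)-\omega(n_l)$. In the third case $n_j<n_i$, and in the fourth
$n_j+n_l<n_i$. So each of the four defects is at least $\theta$. The other
factors of $\mu$ have non--negative defect, and hence $1$ is the only bad
monomial.

Start with the plain ring $\bbF[\tau]$ and apply Proposition~\ref{lift} for
$D=1,2,\dots$. On reaching $x_i$, divide the coefficient ring by the
coefficient $f_i$ of $1$ in the obstruction. We obtain a weighting of $A$
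over the plain ring $\bbF[\tau]/(f_1,\dots,f_k)$. The $f_i$ are homogeneous
of positive degree, so this ring has dimension at least $r-k$ by Krull's
theorem. Now use Lemma~\ref{dimension}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $m_1<\dots<m_d$ be the distinct degrees. In the three cases we define,
respectively,
\[
\omega(m_j)=2^{j+1},\qquad \omega(m_j)=m_j+1,\qquad \omega(m_j)=2j+2 .
\]
Each of these satisfies the hypotheses of Theorem~\ref{odd}; in the last
case the second inequality is vacuous. Take $M$ to be the Borel
construction. By Quillen's theorem \cite{Q}, the Krull dimension of $H^*(M)$
is the largest rank of an isotropy subgroup, and this is therefore at least
$r-k$.
\end{proof}

The hypothesis on the cohomology action can often be dropped.

\begin{lemma}\label{trivial}
Suppose that $H^*(X,\bbZ)$ is the cohomology ring of a product of $k$
spheres and that $E$ acts on $X$. Then the kernel of the action on $H^*(X)$
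has corank at most $k/(p-1)$. In particular the action is trivial if
$p>k+1$.
\end{lemma}

\begin{proof}
The indecomposables of $H^*(X,\bbQ)$ have dimension $k$, and a faithful
rational representation of $(\bbZ/p)^j$ has dimension at least $j(p-1)$. An
element acting trivially on the indecomposables is unipotent and of finite
order, so it acts trivially on $H^*(X,\bbQ)$. As $H^*(X,\bbZ)$ is torsion
free, it also acts trivially mod $p$.
\end{proof}

\begin{example}
For a product of $k$ odd spheres of $d$ distinct dimensions and
$p>2^{d+1}$, every free action of $(\bbZ/p)^r$ satisfies $r\le k+k/(p-1)$.
For $p>2n-1$, case (2) of Theorem~\ref{sharp} shows that the largest
elementary abelian $p$--group acting freely on the manifold $SU(n)$ has rank
$n-1$.
\end{example}

\section{Arbitrary Products of Spheres}

We now keep the defects within a range which is linear in $k$. The price is
that quadratic monomials become bad. Even spheres cause a more serious
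problem: each of them makes all $r$ of the monomials $\e_a$ bad, and we
cannot afford $r$ equations. We will show that these equations are
consequences of the others, by differentiating the relation $x_i^2=0$.

\begin{theorem}\label{general}
If $p>10k$, then $\rho(M)\ge r-(4k^3+3k^2+5k)/6$.
\end{theorem}

\begin{proof}
Choose real numbers $0<\kappa_1<\dots<\kappa_k<1/3$ such that
$1,\kappa_1,\dots,\kappa_k$ are linearly independent over $\bbQ$, and put
\[
\omega_i=2k+2i+\kappa_i,\qquad \delta_i=p-\omega_i .
\]
The thresholds (\ref{threshold}) are $2p-\omega_i$ for $x_i$ and
$2p-2\omega_i$ for $y_i$. All of them are at most $2p-\omega_1<2p-4$.

\smallskip
{\sl The bad monomials.}
No multiple of $s_a$ or of $\e_a\e_b$ is bad. A monomial with at least three
factors has defect at least $3p-3\omega_k$, which exceeds $2p-\omega_1$
because $3\omega_k-\omega_1<10k$. The monomial $\e_ax_j$ has defect
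$2p-2-\omega_j$. It is not bad for $x_i$, since there $j<i$ and
$\omega_j+2<\omega_i$. It is not bad for $y_i$, since
$\omega_k+2<2\omega_1$. There remain the monomials $x_I$ with at most two
factors, and the $\e_a$. By parity, $\e_a$ can be bad only for a generator
$x_i$ of even degree.

\smallskip
{\sl The weighting.}
Fix a small $\eta>0$, to be specified below, and put
$\beta_i=\delta_i+2+\eta$. Start with the plain ring $K=\bbF[\tau]$ and
apply Proposition~\ref{lift} for $D=1,2,\dots$. At each obstruction, divide
$K$ by the coefficients of the $x_I$ with at most two factors. For a
generator $x_i$ we represent the obstruction by the cocycle $\varphi_i$ of
that proposition. If $n_i$ is even, let $b_{i,a}\in K^{n_i}$ be the
coefficient of $\e_a$ in $\varphi_i$. We do not divide by $b_{i,a}$, but
declare it to have defect at least $\beta_i$.

More precisely, at each stage we let $W_vK$ be spanned by the homogeneous
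elements $c\prod b_{i,a}^{\,e_{i,a}}$ satisfying
\[
p\cdot\text{degree}-\sum e_{i,a}\beta_i\le v ,
\]
where the product runs over the $b_{i,a}$ introduced so far. Each change of
$K$ is a map of coefficient rings, so the weightings already constructed can
be carried along by base change. The term $b_{i,a}\e_a$ now has defect at
least $\delta_i+p+\eta$. Thus every obstruction vanishes. We use $\varphi_i$
as the weighted attaching map of $x_i$, and arrive at a weighting of $A$
over a final coefficient ring $K$.

Let us count the equations. The monomial $1$ occurs once for each sphere:
with $x_i$ if $n_i$ is odd, and with $y_i$ if $n_i$ is even. The monomials
in one or two of the $x_j$ contribute at most $\binom i2$ equations for
$x_i$, and at most $\binom{k+1}2$ for $y_i$. The total is at most
\[
k+\binom{k+1}{3}+k\binom{k+1}{2}=\frac{4k^3+3k^2+5k}{6}.
\]
By Krull's theorem and Lemma~\ref{dimension}, it suffices to prove that all
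the $b_{i,a}$ vanish in $K$, for then $K$ is plain.

\smallskip
{\sl Two gaps.}
The associated graded of our model of $A$ is spanned by elements $c\mu$ with
defects
\[
\sum_j(e_j+a_j)\delta_j+(2+\eta)\sum_je_j+(p-2)u+(2p-3)v .
\]
Here $c$ has defect $\sum e_j\beta_j$, the exponent of $x_j$ in $\mu$ is
$a_j\in\{0,1\}$, and $u$ and $v$ count the factors $\e$ and $s$. Only
finitely many choices of these non--negative integers give a value below
$3p$. So if $\eta$ is small enough, such a defect can lie in $[T,T+\eta]$,
for $T=2\delta_i$ or $T=\delta_i+p$, only if the expression equals $T$ when
$\eta$ is replaced by $0$. Since $1,\delta_1,\dots,\delta_k$ are linearly
independent over $\bbQ$, we can compare coefficients and deduce:
\begin{enumerate}
\item[(a)] no $c\mu$ has defect in $[2\delta_i,2\delta_i+\eta]$;
\item[(b)] if $c\mu$ does not involve $x_i$ and has defect in
$[\delta_i+p,\delta_i+p+\eta]$, then $\mu=\e_a$ for some $a$, and $c$ has
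defect $\beta_i$.
\end{enumerate}
Indeed, in (a) the constant term forces every $e_j$ to vanish, and then
$a_i=2$, which is impossible. In (b) we find $e_i=1$, and then $u=1$ and
$v=0$.

\smallskip
{\sl The vanishing of the $b_{i,a}$.}
Suppose that $n=n_i$ is even, and put $x=x_i$ and $w=pn-\delta_i$. By (b),
the cocycle $\varphi_i$ lies in $W_{w-\eta}$. Its image in $\gr_{w-\eta}$ is
\[
\bar\varphi=\sum_a\bar b_{i,a}\e_a\in\gr_{w-\eta}B,
\]
where $\bar b_{i,a}$ is the class of $b_{i,a}$ in the part of $\gr K$ of
defect $\beta_i$. Hence $x$ defines a class in $H^n(W_wA/W_{w-\eta}A)$ with
coboundary $\bar\varphi$. By the Leibniz rule, the connecting map
\[
H^{2n}(W_{2w}A/W_{2w-\eta}A)\to H^{2n+1}(\gr_{2w-\eta}A)
\]
sends $x^2$ to $2x\bar\varphi$. The group on the left is zero by (a), and
$p$ is odd, so $x\bar\varphi=0$.

By (a) we also have $H^{2n}(\gr_{2w-\eta}(A/F_nA))=0$. Therefore
$x\bar\varphi$ is already zero in the cohomology of $\gr_{2w-\eta}F_nA$.
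Project to $F_nA/F_{n-1}A=B\otimes H^n(X)$ and take the coefficient of $x$.
This shows that $\bar\varphi$ is a coboundary in $\gr_{w-\eta}B$. But that
complex is zero in degree $n$, since an element $c\mu$ there would give an
element $c\mu x$ of defect $2\delta_i+\eta$, contrary to (a). We conclude
that $\bar b_{i,a}=0$ for every $a$.

Let $\mathfrak b\subset K$ be the ideal generated by all the $b_{j,a}$. We
have shown that $b_{i,a}$ has defect greater than $\beta_i$. It thus lies in
the sum of $\mathfrak b^2$ and the ideal generated by the $b_{j,a'}$ with
$\beta_j>\beta_i$. Descending induction on $\beta_i$ gives
$\mathfrak b=\mathfrak b^2$. As $\mathfrak b$ is generated in positive
degrees, it is zero.
\end{proof}

\section{Small Primes and Free Actions}

In this section $p$ is any prime. To handle $p\le10k$ we use the following
inequality, which is due to VandeBogert and Walker and is announced for
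finite simplicial sets in \cite{V}. We include a proof.

\begin{lemma}\label{small}
Let $E=(\bbZ/p)^r$ act freely on a connected finite dimensional complex $X$
with $b=\dim H^*(X,\bbF_p)<\infty$. Then $p^r\le b^{p-1}$.
\end{lemma}

\begin{proof}
We may take $X$ to be a finite dimensional simplicial set with a free
action. The number $h=\dim H^*(X/E,\bbF_p)$ is finite and positive. Let $E$
act diagonally on $X^p$, and let $\bbZ/p$ act on $X^p/E$ by permuting the
coordinates cyclically. The fixed simplices are the orbits of the tuples
$(x,gx,\dots,g^{p-1}x)$ with $g\in E$. Since the action is free, the fixed
set consists of $p^r$ disjoint copies of $X/E$. Smith's inequality
(\cite{Bre}, Chapter III), which bounds the total mod $p$ Betti number of
the fixed set by that of the space, gives
\[
p^rh\le\dim H^*(X^p/E,\bbF_p).
\]
On the other hand, $X^p/E$ fibers over $X/E$ with fiber $X^{p-1}$. The
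fundamental group acts on the cohomology of the fiber through the
$p$--group $E$, hence with trivial composition factors. By the Serre
spectral sequence the right hand side is at most $b^{p-1}h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $k\le2$ the theorem follows from \cite{S} and \cite{He}, which give
$r(G)\le k$. Assume that $k\ge3$, and let $E=(\bbZ/p)^r$ be a subgroup of
$G$.

Suppose that $p\le10k$. The function $(p-1)/\log_2p$ is increasing, so
Lemma~\ref{small} yields
\[
r\le\frac{k(p-1)}{\log_2p}\le\frac{10k^2}{\log_230}<3k^2\le k^3 .
\]

Now suppose that $p>10k$. By Lemma~\ref{trivial}, $E$ acts trivially on
$H^*(X,\bbF_p)$. The Borel construction $M$ is homotopy equivalent to the
finite dimensional complex $X/E$, so $\rho(M)=0$. Theorem~\ref{general} gives
\[
r\le\frac{4k^3+3k^2+5k}{6}\le k^3 ,
\]
where the last inequality holds because $k\ge3$.
\end{proof}

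\begin{remark}
For odd spheres, the loss in Theorem~\ref{general} comes entirely from the
quadratic monomials $x_jx_l$. In Theorem~\ref{odd} these are absorbed by the
function $\omega$, which may then grow exponentially with $d$. It would be
interesting to use the Jacobi identity satisfied by their coefficients to
absorb them with a function of linear growth.
\end{remark}

\end{document}
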